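\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title{A Short Proof of Decidability for the Elementary Theory of a Torsion-Free Hyperbolic Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kharlampovich and Myasnikov showed that a torsion-free hyperbolic group has decidable elementary theory, and that Sela's reduction of formulas to boolean combinations of $\forall\exists$-formulas can be carried out by an algorithm. We give a short proof of both results. A back-and-forth argument on an asymptotic cone shows that an explicit recursive list of true axioms decides every sentence about the group.
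\end{abstract}

\section{Introduction}

Let $\Gamma$ be a torsion-free hyperbolic group with a finite generating set $A$. We use the language of groups with constants for the elements of $A$. By a theorem of Sela \cite{Sela}, every formula defines over $\Gamma$ the same set as some boolean combination of $\forall\exists$-formulas. His result is not algorithmic. We will give new proofs of the following two theorems of Kharlampovich and Myasnikov \cite{KM}.

\begin{theorem}\label{main}
There is an algorithm that turns any first-order formula into a boolean combination of $\forall\exists$-formulas equivalent to it over $\Gamma$.
\end{theorem}

\begin{theorem}\label{dec}
The set of first-order sentences true in $\Gamma$ is recursive.
\end{theorem}

In \cite{KM}, Theorem \ref{dec} is deduced from Theorem \ref{main} and a separate decision procedure for $\forall\exists$-sentences. We go in the opposite direction. Theorem \ref{dec} will be proved in Section \ref{sec:dec} for all sentences at once, without any quantifier elimination. Theorem \ref{main} will follow in Section \ref{sec:qe} by enumeration. Sela's theorem is used only there, to see that the enumeration stops. We also obtain a bound on witnesses, in which $|x|$ denotes the largest word length of an entry of the tuple $x$.

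\begin{theorem}\label{linear}
Suppose that $\Gamma$ is not cyclic. Given a formula $\psi(p,x)$, one can compute $C$ such that, for every tuple $p$, if $\psi(p,x)$ has a solution in $\Gamma$ then it has one with $|x|\le C(|p|+1)$.
\end{theorem}

The existential theory of a free group was decided by Makanin \cite{Mak}. Equations over $\Gamma$ were solved in \cite{RS95}, and the existential theory of $\Gamma$ was decided in \cite{Dah,Sela}. The full theory of a free group is treated in \cite{KMel}; see \cite{SelaRep,KMrep} for a discussion of that proof. To our knowledge, the only earlier proof of Theorems \ref{main} and \ref{dec} is that of \cite{KM}, which builds on \cite{KMel,KMT,GW,Sela}. It needs canonical representatives, effective JSJ decompositions and Hom-diagrams, the implicit function theorem, a uniform bound on the number of algebraic solutions, and the termination of two iterative procedures. Our proof of Theorem \ref{dec} uses none of these, nor Makanin's algorithm.

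The idea is as follows. We list some true axioms about $\Gamma$ and its word length, and take a saturated model of them. For an infinite number $\ell$, the group $G$ of elements of length $O(\ell)$ acts on an $\R$-tree. The stabilizer of the base point is the group $B$ of elements of length $o(\ell)$. We show that every tuple in $G$ has the same type over $B$ as a tuple of half its length. Hence a shortest witness for a formula is never much longer than the parameters. It follows that the group in the model is an elementary extension of $\Gamma$, and G\"odel's completeness theorem supplies the algorithm. Apart from standard facts, we quote a bound on conjugators \cite{BH} and four results on trees and laminations (Propositions \ref{rips}--\ref{orbit}). None of them concerns logic or algorithms.

Several ideas are borrowed. The tree is the asymptotic cone, in the form of \cite{DW}, and its use goes back to Bestvina and Paulin \cite{Bes,Pau}. The plan of contradicting minimality is the shortening argument of Rips and Sela \cite{RS94}; we apply it to all of $G$ rather than to a finitely generated subgroup. The generic segments of Section \ref{sec:generic} play the role of Merzlyakov's words \cite{Mer} and of the test sequences and generic families of \cite{Sela,KMel}. The back-and-forth over $B$ is modelled on the model theory of valued fields \cite{AK}. For related work on nonstandard free groups and on the model theory of $\R$-trees, see \cite{MN,CH}.

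For cyclic $\Gamma$, decidability and elimination down to existential formulas are classical. Until Section \ref{sec:qe} we assume that $\Gamma$ is not cyclic, and so is non-abelian.

\section{Preliminary facts}

\subsection{A recursive list of axioms}

Consider the two-sorted structure formed by the group $\Gamma$ with its constants, by $(\mathbb N,0,1,+,<)$, and by the word length $|\cdot|:\Gamma\to\mathbb N$. Let $\cT$ consist of the following axioms, where $\delta$ and $\kappa$ are fixed integers.
\begin{itemize}
\item[(T1)] Presburger arithmetic, and the least number principle for every formula of the two-sorted language, with parameters.
\item[(T2)] The group axioms, the equalities and inequalities between words in $A$ that hold in $\Gamma$, and for each $n\in\mathbb N$ a sentence listing the elements of length at most $n$.
\item[(T3)] The group is torsion-free, and centralizers of non-trivial elements are abelian and malnormal.
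\item[(T4)] The function $|g^{-1}h|$ is a metric satisfying the four-point hyperbolicity condition with constant $\delta$. For every $n\le|g|$ there is $h$ with $|h|=n$ and $|h^{-1}g|=|g|-n$.
\item[(T5)] For every $g\ne1$ and every $n$, some $z$ commuting with $g$ has $n\le|z|\le n+|g|$.
\item[(T6)] If the pairs $(g_1,g_2)$ and $(h_1,h_2)$ are conjugate, then they are conjugate by an element of length at most $\kappa(|g_1|+|g_2|+|h_1|+|h_2|)$.
\end{itemize}
For suitable $\delta$ and $\kappa$ these axioms hold in $\Gamma$. In (T5) one takes a power of $g$, and (T6) is the linear bound of Bridson and Howie \cite{BH}. The list is recursive because the word problem in $\Gamma$ is solvable. Note that (T3) implies uniqueness of roots.

\subsection{Actions on real trees}

An \emph{arc} is a non-degenerate compact segment. Two subsets of an $\R$-tree \emph{overlap} if they share an arc. A family of subtrees is \emph{transverse} if distinct members do not overlap. A group is \emph{freely indecomposable relative to} a family of subgroups if it fixes a vertex in every action on a simplicial tree with trivial edge stabilizers in which those subgroups are elliptic.

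Let $Q=\pi_1(\Sigma)$, where $\Sigma$ is a compact surface with $\chi(\Sigma)<0$, possibly non-orientable and possibly with boundary. A \emph{surface action} is the action of $Q$ on the tree $P$ dual to an arational (minimal and filling) measured lamination. We use the following standard properties.
\begin{itemize}
\item[(S1)] The action is minimal and irreducible, so $P$ is not a line. The non-trivial point stabilizers are the boundary subgroups.
\item[(S2)] The action is indecomposable \cite{Gui}: for arcs $I,J\subset P$ there are $q_1,\dots,q_n\in Q$ such that the $q_iI$ cover $J$ and each overlaps the next. Consequently, if $P$ lies in a larger $Q$-tree and overlaps a member of a $Q$-invariant transverse family, then it lies in that member.
\item[(S3)] $Q$ is freely indecomposable relative to its boundary subgroups. A non-cyclic finitely generated subgroup of infinite index splits freely relative to its intersections with them.
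\end{itemize}

The first result is the structure theorem of Rips and Sela, in the form proved by Guirardel.

\begin{prop}[{\cite[Theorem 5.1]{Gui}}]\label{rips}
Let a finitely generated torsion-free group $R$ act minimally and non-trivially on an $\R$-tree with trivial arc stabilizers. Suppose that $R$ is freely indecomposable relative to finitely many elliptic subgroups. Then there is an invariant transverse family of subtrees such that every arc is covered by finitely many members, and the action of each member's stabilizer is either a surface action or an action on a line with dense orbits.
\end{prop}

The general statement also allows simplicial pieces. Here these would give a relative free splitting of $R$.

\begin{prop}[{\cite[Theorem 5.3]{Hor}}]\label{horbez}
Let a countable group $L=L_0*\dots*L_k*F$, with $F$ free of finite rank, act minimally and non-trivially on an $\R$-tree $Z$ with trivial arc stabilizers, each $L_i$ being elliptic. Then there are minimal simplicial metric $L$-trees $Z_n$, with trivial edge stabilizers and each $L_i$ elliptic, and equivariant $1$-Lipschitz maps $Z_n\to Z$, such that translation lengths in $Z_n$ converge to those in $Z$.
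\end{prop}

\begin{prop}[{Imanishi; \cite[Theorem 3.1]{GLP}}]\label{imanishi}
Let $D$ be a finite disjoint union of arcs, equipped with finitely many isometries between open subintervals. There is a finite set $V\subset D$, containing the endpoints, such that $D\setminus V$ is a finite disjoint union of open invariant sets $U$, each of one of two kinds.
\begin{enumerate}
\item A \emph{minimal component}: every orbit in $U$ is dense in $U$.
\item A \emph{finite family}: each of the given isometries and their inverses either is undefined on an interval of $U$ or maps it onto an interval of $U$, and any two intervals of $U$ are related by a composition of these maps.
\end{enumerate}
Here the intervals of $U$ are its connected components.
\end{prop}

Let $\Mod(Q)$ be the group of automorphisms of $Q=\pi_1(\Sigma)$ that are induced by homeomorphisms and send every boundary element to a conjugate of itself.

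\begin{prop}\label{orbit}
Let $\lambda$ be the translation length function of a surface action of $Q$, and let $t>0$. Then $t\lambda$ is a pointwise limit of functions $\lambda\circ\alpha$ with $\alpha\in\Mod(Q)$.
\end{prop}

\begin{proof}
By \cite[Theorem 1.4]{EGPS}, the closure of the mapping class group orbit of a non-zero measured lamination without closed leaves consists of all measured laminations without one-sided closed leaves. The orientable case is due to \cite{LM}, and the exceptional surfaces excluded in \cite{EGPS} carry no arational lamination. This gives the statement for the group of all automorphisms induced by homeomorphisms. In that group $\Mod(Q)$ is normal, of finite index $m$, say. Approximate $t^{1/m}\lambda$ using automorphisms from a single coset. Products of $m$ such automorphisms lie in $\Mod(Q)$ and approximate $t\lambda$.
\end{proof}

\section{The action on an asymptotic cone}

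A set is \emph{small} if its cardinality is at most $2^{\aleph_0}$. A model is called \emph{saturated} if it is $(2^{\aleph_0})^+$-saturated. In this section and the next we fix a saturated model of $\cT$, with group sort $N$, and an infinite number $\ell$ in it. Put
\[
\|g\|=\inf\{m/n: m,n\in\mathbb N_{>0},\ n|g|\le m\ell\},\qquad G=\{g:\|g\|<\infty\},\qquad B=\{g:\|g\|=0\}.
\]
Then $\Gamma\le B\le G$. By (T4) and saturation, $Y=G/B$ with the metric $\|g^{-1}h\|$ is geodesic and $0$-hyperbolic, so it is an $\R$-tree. The group $G$ acts transitively on $Y$, and $B$ is the stabilizer of the base point $o$. We write $I_g=[o,go]$. Translates are always taken under $G$, and $C(g)$ is the centralizer in $G$.

A condition $\|g\|\le r$ or $\|g\|\ge r$ is a countable set of formulas. We will therefore use saturation in this form: a small system of first-order conditions and such inequalities, in a small set of unknowns, has a solution provided that every finite subsystem can be solved with arbitrarily small errors in the inequalities. The same applies to prescribed translation lengths of elements of bounded norm, since the translation length of $g$ is $\max(0,\|g^2\|-\|g\|)$.

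\subsection{Periodic lines}

\begin{lemma}\label{lines}
If $g\in G$ is non-trivial and elliptic, then $\Fix(g)$ is a line. The stabilizer of this line is $C(g)$, which acts on it transitively by translations. These lines form a transverse family.
\end{lemma}

\begin{proof}
We may assume $g\in B$. If $g$ fixes $xo$, then $x^{-1}gx\in B$, so (T6) gives $b\in B$ with $xb^{-1}\in C(g)$. Thus the abelian group $C(g)$ is transitive on the subtree $\Fix(g)$. By (T5) some $z\in C(g)$ moves $o$. It then moves every point of $\Fix(g)$, so it is hyperbolic. Its axis is $C(g)$-invariant and hence equals $\Fix(g)$. Every element of $C(g)$ acts on it by a translation, since it commutes with $z$.

Suppose that $g,h\ne1$ both fix $o$ and $xo\ne o$. By (T6) some $xb^{-1}$ with $b\in B$ commutes with both. This element is non-trivial, so $C(g)=C(h)$ and $\Fix(g)=\Fix(h)$. This proves transversality. In particular, an element that preserves $\Fix(g)$ normalizes $C(g)$, and so lies in it by (T3).
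\end{proof}

We call these lines \emph{periodic}, and put
\[
\Pi=\{x\in G: B\cap xBx^{-1}\ne1\}=\{x\in G: I_x\text{ lies in a periodic line}\}.
\]
By saturation,
\begin{equation}\label{gap}
\text{if }x\in G\setminus\Pi,\text{ there is }\varepsilon>0\text{ such that no }g\ne1\text{ has }\|g\|,\|x^{-1}gx\|\le\varepsilon.
\end{equation}

\subsection{Surface trees}

A subgroup $Q\le G$ is a \emph{surface subgroup} if its action on its minimal subtree is a surface action. That subtree is then a \emph{surface tree}. By (S1) and (S2), a surface tree overlaps no periodic line.

\begin{lemma}\label{aperiodic}
Let $R\le G$ be finitely generated, non-elliptic, and freely indecomposable relative to finitely many elliptic subgroups. Suppose that $R$ preserves a subtree that overlaps no periodic line. Then Proposition \ref{rips} applies to the minimal subtree of $R$ and yields only surface actions. If $Q\le R$ is a surface subgroup with tree $P$, then $P$ belongs to the resulting family and $Q$ has finite index in $\Stab_R(P)$.
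\end{lemma}

\begin{proof}
Arc stabilizers are trivial by Lemma \ref{lines}. A line with dense orbits admits arbitrarily short non-trivial translations, which (\ref{gap}) forbids. By (S2), $P$ lies in a member $P'$ of the family, and transversality gives $Q\le\Stab_R(P')$. The boundary subgroups of $Q$ are elliptic, so they lie in boundary subgroups of $\Stab_R(P')$. By (S3) the index is finite. Hence $P=P'$.
\end{proof}

\begin{lemma}\label{surfaces}
The surface trees form a transverse family. If $Q$ is a surface subgroup with tree $P$, then $\Stab_G(P)$ is a surface subgroup containing $Q$ with finite index.
\end{lemma}

\begin{proof}
Let $Q_1,Q_2$ be surface subgroups whose trees $P_1,P_2$ share an arc $J$, and let $R=\langle Q_1,Q_2\rangle$. We claim that the natural map $Q_1*Q_2\to R$ is not injective. We use the familiar polynomial growth of orbits of partial isometries of an interval.

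Take three disjoint subarcs of $J$. By (S2), $J$ is covered by finitely many $Q_i$-translates of each of them. So there is a finite set $S_i\subset Q_i\setminus\{1\}$ such that each point of $J$ is sent into $J$ by at least two elements of $S_i$. Choose $p\in J$ with trivial stabilizer in $R$. This is possible because $R$ is countable and each non-trivial element fixes at most one point of $J$. There are at least $2^n$ words of length $n$, with letters alternately in $S_1$ and $S_2$, that keep $p$ in $J$ at every step. Each letter $s$ acts on $J\cap s^{-1}J$ as $t\mapsto\pm t+c_s$, so the number of resulting points is polynomial in $n$. For large $n$ two of the words are therefore equal in $R$. This proves the claim.

Suppose that a group containing $Q_1$ and $Q_2$ acts on a simplicial tree with trivial edge stabilizers, with the boundary subgroups of both elliptic. By (S3) each $Q_i$ fixes a unique vertex. By the claim these two vertices coincide.

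It follows that $R$ is freely indecomposable relative to these boundary subgroups. Apply Lemma \ref{aperiodic} to the subtree $R(P_1\cup P_2)$, each arc of which is covered by finitely many surface trees. It shows that $P_1$ and $P_2$ belong to one transverse family, so $P_1=P_2$.

Now let $R$ be any finitely generated group with $Q\le R\le\Stab_G(P)$. Applying the same observation to $Q$ and $gQg^{-1}$ for all $g\in R$, we see that $R$ is freely indecomposable relative to the boundary subgroups of $Q$. By Lemma \ref{aperiodic}, $R$ is a surface subgroup and $[R:Q]=\chi(Q)/\chi(R)\le|\chi(Q)|$. An $R$ with the largest index is $\Stab_G(P)$.
\end{proof}

By transversality, a segment overlaps only countably many periodic lines and surface trees.

\begin{lemma}\label{rescale}
Let $P$ be a surface tree with stabilizer $Q$, let $\mu>0$, and let $\mathcal S$ be a small set of surface trees. There are a surface tree $P'$ with no translate in $\mathcal S$, an isomorphism $\rho:Q\to\Stab_G(P')$, and a $\rho$-equivariant homothety $h$ of ratio $\mu$ from $P$ onto $P'$, such that $\rho(q)$ is conjugate to $q$ in $G$ for every boundary element $q$.
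\end{lemma}

\begin{proof}
Let $\lambda$ be the translation length function of $Q$, and let $S\ni1$ be a finite generating set. Fix $M>\max_{s,s'\in S}\mu\lambda(ss')$. Impose the following conditions on unknowns $\rho(q)$, $q\in Q$.
\begin{enumerate}
\item $\rho$ is an injective homomorphism, $\|\rho(s)\|\le M$ for $s\in S$, and the translation length function of $\rho$ is $\mu\lambda$.
\item If $q$ is a boundary element, then $\rho(q)$ is conjugate to $q$ in $N$.
\item If $q$ is hyperbolic and is not an $n$-th power in $Q$, then $\rho(q)$ is not an $n$-th power in $G$.
\item $\rho$ is not conjugate in $G$ to any homomorphism $Q\to\Stab_G(P'')$, $P''\in\mathcal S$, whose length function is $\mu\lambda$.
\end{enumerate}
In 3 and 4 we forbid roots and conjugators of length at most $m\ell$, separately for each $m\in\mathbb N$. This makes the conditions a small system.

Given a finite subsystem, use Proposition \ref{orbit}, with $t\ne\mu$ close to $\mu$, to find $\alpha\in\Mod(Q)$ such that $\lambda\circ\alpha$ is close to $\mu\lambda$ but different from it. The subtrees $\{p:d(p,\alpha(s)p)\le M\}$, $s\in S$, meet pairwise by the choice of $M$. So they have a common point $go$. Then $g^{-1}\alpha(\cdot)g$ satisfies 1 approximately, and satisfies 2 and 4. It also satisfies 3: a root of a hyperbolic element of $Q$ preserves its axis, and so lies in $Q$ by Lemma \ref{surfaces}.

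Let $\rho$ solve the whole system. A minimal irreducible action is determined by its length function \cite{CM}. Hence the minimal subtree $P'$ of $\rho(Q)$ is a surface tree, and $h$ exists. Let $g\in\Stab_G(P')$ be hyperbolic. By Lemma \ref{surfaces} some power $g^n$, $n>0$, lies in $\rho(Q)$. By 3 and uniqueness of roots, so does $g$. Hyperbolic elements generate $\Stab_G(P')$, so this group is $\rho(Q)$. Condition 4 shows that no translate of $P'$ is in $\mathcal S$. By (T6) the conjugators in 2 can be taken in $G$.
\end{proof}

\subsection{Generic segments}\label{sec:generic}

\begin{lemma}\label{generic}
Let $X\subset G$ be small and let $r_1,\dots,r_n>0$. There are $w_i\in G$ with $\|w_i\|=r_i$ such that
\begin{enumerate}
\item if $gI_{w_i}$ overlaps $I_{w_j}$, then $i=j$ and $g=1$;
\item no translate of $I_{w_i}$ overlaps a periodic line or a segment $I_x$ with $x\in X$.
\end{enumerate}
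\end{lemma}

\begin{proof}
It suffices to find one such element $w$, of norm $r=\sum r_i$, and cut it into pieces. The statement about periodic lines follows from 1. The length of $gI_x\cap I_w$ is
\[
\tfrac12\bigl|\,\|g\|+\|w^{-1}gx\|-\|gx\|-\|w^{-1}g\|\,\bigr|.
\]
Thus the requirements form a small set of formulas, each bounding such an expression for all $g$ with $|g|\le m\ell$ (and $g\ne1$ in the case of self-overlaps). By saturation we may assume that $X$ is finite, and we need only exclude overlaps of a given length $\eta>0$.

Take non-commuting $a,b\in\Gamma$. Let $w=z_1\cdots z_k$, with the $z_i$ alternately in $C(a)$ and $C(b)$. Choose the norms $\|z_i\|$ positive, pairwise distinct, less than $\eta/4$, and with sum $r$. Choose them also outside the countable set of lengths of intersections of the $I_x$ with periodic lines. By Lemma \ref{lines}, $I_w$ is a concatenation of pieces $I_w\cap\Lambda_i$ of length $\|z_i\|$, where the $\Lambda_i$ are periodic lines. No other periodic line overlaps $I_w$.

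A subarc of $I_w$ of length $\eta$ contains in its interior two consecutive pieces, say those on $\Lambda_i$ and $\Lambda_{i+1}$. By the choice of norms, it cannot lie in a translate of any $I_x$. If it lies in $gI_w$, then $g$ preserves $\Lambda_i$ and $\Lambda_{i+1}$, because the norms are distinct. So $g$ belongs to two distinct centralizers, and $g=1$ by (T3).
\end{proof}

\section{Homotheties of convex subgroups}

\subsection{Convex subgroups}

A product $x_1\cdots x_n$ is \emph{reduced} if its norm is $\sum\|x_i\|$.

\begin{definition}
A non-empty set $\cX=\cX^{-1}\subset G$ is \emph{hereditary} if $x',x''\in\cX$ whenever $x'x''\in\cX$ is a reduced product. A hereditary subgroup is called \emph{convex}. For $\mu>0$, a \emph{$\mu$-map} is an injection $F:\cX\to G$, defined on a hereditary set and identical on $B$, such that
\[
\|F(x)\|=\mu\|x\|,\qquad F(x^{-1})=F(x)^{-1},\qquad F(x)=F(x')F(x'')
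\]
for all $x\in\cX$ and all reduced factorizations $x=x'x''$.
\end{definition}

A hereditary set satisfies $B\subset\cX=B\cX B$, and a $\mu$-map satisfies $F(bxb')=bF(x)b'$ for $b,b'\in B$. A subgroup $H$ is convex exactly when $B\le H$ and $Ho$ is a subtree. In that case the translates of $Ho$ correspond to the cosets of $H$, so they \emph{partition} $Y$. By (S2), a surface tree that overlaps one of them lies in it.

\begin{lemma}\label{glue}
If $\cX$ is hereditary, then $H=\langle\cX\rangle$ is convex and consists of the reduced products of elements of $\cX$. Every $\mu$-map $F$ on $\cX$ extends to a monomorphism $f:H\to G$ that multiplies norms by $\mu$ and has convex image.
\end{lemma}

\begin{proof}
The reduced products form a hereditary set. For any $g,h\in G$, the centre of the tripod with vertices $o,go,gho$ gives reduced factorizations
\begin{equation}\label{tripod}
g=g'c,\qquad h=c^{-1}h',\qquad gh=g'h'.
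\end{equation}
So this set is a subgroup.

For a reduced product put $f(x_1\cdots x_n)=F(x_1)\cdots F(x_n)$. Two reduced factorizations of $g$ can be refined so as to cut $I_g$ at the same points. They then differ only by moving elements of $B$ between neighbouring factors. Thus $f$ is well defined, and it is a homomorphism by (\ref{tripod}).

Let $x,y\in\cX$, and suppose that $I_{F(x)}$ and $I_{F(y)}$ share an initial arc of length $\mu t$. Take reduced factorizations $x=x'x''$ and $y=y'y''$ with $\|x'\|=\|y'\|=t$. Then $F(x')=F(y')b=F(y'b)$ for some $b\in B$. Since $F$ is injective, $x'=y'b$, so $I_x$ and $I_y$ overlap. Therefore $f$ sends a reduced product of factors of positive norm to a path without backtracking, which is a geodesic. So $f$ multiplies norms by $\mu$. It is injective because it is identical on $B$, and $f(H)o$ is a subtree because it is homothetic to $Ho$.
\end{proof}

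The set $\Pi$ is hereditary. Call a convex subgroup \emph{admissible} if it is generated by $\Pi$ together with a small set. Let $\cF_\mu$ be the set of isomorphisms between admissible subgroups that are identical on $B$ and multiply norms by $\mu$. The inverse of such a map lies in $\cF_{1/\mu}$. The set $\cF_\mu$ is closed under unions of countable chains, and its members preserve $\Pi$, by the definition of $\Pi$. We will show that $\cF_\mu$ is a back-and-forth system.

\subsection{First step: periodic lines}

\begin{lemma}\label{start}
$\cF_\mu$ is not empty.
\end{lemma}

\begin{proof}
Let $K$ be the stabilizer of a periodic line through $o$. Signed translation length is an epimorphism $K\to\R$ with kernel $K\cap B$. Every real number is the image of an $n!$-th power, for each $n$. By saturation it is the image of an element with roots of all orders. These elements form a $\mathbb Q$-vector space, so $K\cong(K\cap B)\times\R$. Let $\theta_K$ be the identity on the first factor and multiplication by $\mu$ on the second.

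Make this choice for one $K$ in each $B$-conjugacy class, and transport it by conjugation. There is no ambiguity, since $K$ is abelian and is its own normalizer. Every $x\in\Pi\setminus B$ has the form $kb$ with $k\in K$ and $b\in B$, for a unique $K$. Put $F(x)=\theta_K(k)b$, and let $F$ be identical on $B$. This is a $\mu$-map of $\Pi$ onto itself, whose inverse is defined by the $\theta_K^{-1}$. By Lemma \ref{glue} it extends to an automorphism of $\langle\Pi\rangle$ lying in $\cF_\mu$.
\end{proof}

\subsection{Second step: surface trees}

\begin{lemma}\label{addsurface}
Let $f:H\to H'$ belong to $\cF_\mu$, and let $P$ be a surface tree. Then $f$ has an extension in $\cF_\mu$ with domain $H_1$ such that $P$ lies in a translate of $H_1o$.
\end{lemma}

\begin{proof}
We may assume that $P$ overlaps no translate of $Ho$. Write $H'=\langle\Pi,X'\rangle$ with $X'$ small. A surface tree that overlaps a translate of $H'o$ has a translate that overlaps some $I_x$ with $x\in X'$. The surface trees overlapping these segments form a small set. So Lemma \ref{rescale} gives $P',\rho,h$ such that $P'$ overlaps no translate of $H'o$.

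Let $Q=\Stab_G(P)$ and $\tilde P=\{u\in G:uo\in P\}$, and define $\tilde P'$ likewise. For a representative $u$ of each double coset in $Q\backslash\tilde P/B$, we choose $u'$ with
\[
u'o=h(uo),\qquad u'^{-1}\rho(q)u'=u^{-1}qu\quad\text{for all }q\in\Stab_Q(uo).
\]
If this stabilizer is trivial, the second condition is empty. Otherwise the stabilizer is generated by a boundary element $q$. Since $\rho(q)$ is conjugate to $q$, some $u'$ satisfies the second condition. Both $u'o$ and $h(uo)$ then lie on $\Fix(\rho(q))$. By Lemma \ref{lines}, multiplying $u'$ on the left by an element of $C(\rho(q))$ achieves the first condition too.

The formula $\tilde h(qub)=\rho(q)u'b$ now defines a bijection $\tilde P\to\tilde P'$ covering $h$. On the hereditary set $\cX=\{u^{-1}v:u,v\in\tilde P\}$ put
\[
F(u^{-1}v)=\tilde h(u)^{-1}\tilde h(v).
\]
This is the identity on $B$. If $u^{-1}v=u_1^{-1}v_1\notin B$, then $u_1u^{-1}=v_1v^{-1}$ maps an arc of $P$ into $P$, so it lies in $Q$ by Lemma \ref{surfaces}. Hence $F$ is well defined. The same argument for $P'$ shows that $F$ is injective, and so it is a $\mu$-map.

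We have $\cX\cap H=B=F(\cX)\cap H'$. Thus $f\cup F$ is a $\mu$-map on $H\cup\cX$, and Lemma \ref{glue} extends it. The new domain and image are admissible because $P$ is a small set.
\end{proof}

\subsection{Approximation by free products}

\begin{definition}
A \emph{weighted extension} of a subgroup $H\le G$ is a free product $H*F(E)$, with $E$ finite, together with weights $r(e)>0$ for $e\in E$ and a homomorphism $\pi:H*F(E)\to G$ that is identical on $H$ and satisfies $\|\pi(e)\|\le r(e)$. An element $u$ with normal form $h_0e_1^{\pm1}h_1\cdots e_n^{\pm1}h_n$ has \emph{weight} $r(u)=\sum\|h_i\|+\sum r(e_i)$.
\end{definition}

Weight is subadditive, and $\|\pi(u)\|\le r(u)$. Let $W$ be the set of $g\in G$ such that $I_g$ overlaps no periodic line and no surface tree. This is a convex subgroup.

\begin{lemma}\label{thin}
Let $L\le W$ and $1\ne B_0\le L\cap B$ be finitely generated. Let $X\subset L$ be finite and $\eta>0$. There are a weighted extension of $B$ and a homomorphism $\sigma:L\to B*F(E)$, identical on $B_0$, such that $\pi\sigma=\mathrm{id}$ and $r(\sigma(x))\le\|x\|+\eta$ for $x\in X$.
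\end{lemma}

\begin{proof}
We may assume $L\not\le B$. The convex hull $Z$ of $Lo$ overlaps no periodic line and no surface tree. In particular, it has trivial arc stabilizers. Fix $1\ne b\in B_0$. For $x\in L\setminus B$, the element $bxbx^{-1}$ has translation length $2\|x\|$, and its axis contains $o$. Hence $Z$ is minimal.

Let $L=L_0*\dots*L_k*F$ be a Grushko decomposition relative to $B_0$, with $B_0\le L_0$. By Lemma \ref{aperiodic} every $L_i$ is elliptic in $Z$. The only point of $Z$ fixed by $B_0$ is $o$, so $L_0\le B$. Take the trees $Z_n$ and maps $h_n:Z_n\to Z$ of Proposition \ref{horbez}. Let $o_n$ be the vertex fixed by $L_0$; then $h_n(o_n)=o$. The translation length of $bxbx^{-1}$ in $Z_n$ is $2d(o_n,xo_n)$. So we can fix $n$ such that $d(o_n,xo_n)\le\|x\|+\eta$ for all $x\in X$.

Let $E$ contain one oriented edge $e$ from each orbit of edges of $Z_n$, and let $r(e)$ be its length. Choose $g_e,g'_e\in G$ such that $h_n$ sends the ends of $e$ to $g_eo$ and $g'_eo$. Put $\pi(e)=g_e^{-1}g'_e$. For $\gamma\in L$, label the ends of the edge $\gamma e$ by $\gamma g_e$ and $\gamma g'_e$. This is unambiguous because edge stabilizers are trivial.

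Given $x\in L$, take an edge path from $o_n$ to $xo_n$. Read the labels along it, putting $1$ at the beginning and $x$ at the end. Successive labels at the same vertex differ by an element of $B$ on the right. We obtain an expression $x=b_0\pi(e_1)^{\pm1}b_1\cdots\pi(e_m)^{\pm1}b_m$, and we put
\[
\sigma(x)=b_0e_1^{\pm1}b_1\cdots e_m^{\pm1}b_m.
\]
Backtracking does not change this element, so it does not depend on the path. Concatenating paths shows that $\sigma$ is a homomorphism. The empty path gives $\sigma(x)=x$ for $x\in L_0$, and the geodesic gives the bound on weights.
\end{proof}

\begin{lemma}\label{approx}
Let $H$ be admissible, $X\subset G$ finite, and $\eta>0$. Suppose that every surface tree overlapping some $I_x$, $x\in X$, lies in a translate of $Ho$. Then there are a weighted extension of $H$ and a map $\sigma:X\to H*F(E)$ such that
\begin{enumerate}
\item $\pi\sigma(x)=x$ and $r(\sigma(x))\le\|x\|+\eta$ for $x\in X$;
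\item $\sigma(x)=x$ for $x\in X\cap H$;
\item $\sigma(x)\sigma(y)=\sigma(z)$ whenever $x,y,z\in X$ and $xy=z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be the disjoint union of the non-degenerate segments $I_x$, $x\in X$. For each relation $xy=z$ in $X$, the segments $I_x$, $xI_y$, $I_z$ form a tripod. Each non-degenerate leg lies on two of them. Its interior therefore defines a partial isometry of $D$, induced by an element of $G$. Apply Proposition \ref{imanishi} to these isometries.

\emph{Three types of interval.} Say that one of the resulting sets $U$ has \emph{type $H$} if the closure of each of its intervals lies in a translate of $Ho$. Otherwise it has \emph{type $W$} if it is a minimal component, and \emph{type $E$} if it is a finite family.

A minimal component $U$ that overlaps a translate of $Ho$ has type $H$. Indeed, by density of orbits, each point of $U$ has a neighbourhood lying in a translate of $Ho$. Now consider the germ of an interval of $U$ at one of its endpoints. This germ has infinitely many images under compositions of the partial isometries, since otherwise nearby points would have finite orbits. One of the images is based outside $V$, hence at a point of $U$. So the endpoint has a closed one-sided neighbourhood lying in a translate of $Ho$. The translates are disjoint, and the assertion follows by connectedness.

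Thus intervals of type $W$ overlap no translate of $Ho$, and so no periodic line and no surface tree. The intervals of a finite family are translates of one another. It follows that, for $x\in X\cap H$, all intervals in $I_x$ have type $H$.

For each family of type $E$ take a letter $e$. Choose one interval of the family, with endpoints $uo$ and $vo$, and put $\pi(e)=u^{-1}v$ and $r(e)=\|\pi(e)\|$. Then $\pi(e)\notin\Pi$. No non-trivial element fixes this interval. None reverses it either, since its square would fix it. Therefore an expression $b\,\pi(e)^{\pm1}b'$ with $b,b'\in B$ is determined by its value. Let $E_1$ be the set of these letters, and form the abstract group
\[
K=(H*_BW)*F(E_1).
\]

\emph{Lifting to $K$.} Let $J\subset D$ be an oriented segment whose endpoints do not lie inside intervals of type $E$. Let $uo$ and $vo$ be these endpoints. Subdivide $J$ at its points of $V$, and choose $u=u_0,u_1,\dots,u_m=v$ representing the subdivision points. According to its type, the factor $u_{i-1}^{-1}u_i$ lies in $H$, lies in $W$, or equals $b\,\pi(e)^{\pm1}b'$. Regard it respectively as an element of the factor $H$, as an element of the factor $W$, or as $be^{\pm1}b'$. Let $\langle J;u,v\rangle\in K$ be the product. If $J$ is a point, put $\langle J;u,v\rangle=u^{-1}v\in B$.

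The lift does not depend on the intermediate $u_i$, because $B$ is amalgamated. It is unchanged by further subdivision of intervals of type $H$ or $W$. It is multiplicative under concatenation and is inverted by reversal. The endpoints of the legs do not lie inside intervals of type $E$, and the partial isometries preserve types and families. So, if $g$ identifies the two copies $J,J'$ of a leg, then $\langle J;u,v\rangle=\langle J';gu,gv\rangle$.

Put $\hat x=\langle I_x;1,x\rangle$. Then $\hat x=x$ for $x\in X\cap H$. If $xy=z$, cut the three segments at the centre of the tripod, using (\ref{tripod}). This gives $\hat x=ac$, $\hat y=c^{-1}d$ and $\hat z=ad$, where $a,c,d$ are the lifts of the legs. Hence $\hat x\hat y=\hat z$.

\emph{Removing $W$.} These finitely many equalities already hold in $(H*_{B_0}L)*F(E_1)$, for some finitely generated $L\le W$ and $1\ne B_0\le L\cap B$. Apply Lemma \ref{thin} to $L$ and to the finitely many factors of type $W$, with a small enough error, and let $E_2$ be its alphabet. We obtain a homomorphism from $(H*_{B_0}L)*F(E_1)$ to $H*F(E_1\sqcup E_2)$ that is identical on $H$ and $E_1$. Let $\sigma(x)$ be the image of $\hat x$. The norms of the factors of $\hat x$ add up to $\|x\|$, which gives the bound on weights.
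\end{proof}

\subsection{General step}

\begin{prop}\label{extend}
For every $f\in\cF_\mu$ and $y\in G$, some extension of $f$ in $\cF_\mu$ is defined at $y$.
\end{prop}

\begin{proof}
Let $f:H\to H'$. Applying Lemma \ref{addsurface} countably many times, we may assume that every surface tree overlapping $I_y$ lies in a translate of $Ho$.

Write $H=\langle\Pi,S\rangle$ with $S$ small. For $z\in S\cup\{y\}$ and $0\le t\le\|z\|$, choose $z_t$ representing the point of $I_z$ at distance $t$ from $o$. Let $X$ be the small set of all elements $z_s^{-1}z_t$. Then $\cX=\Pi\cup BXB$ is hereditary, and it generates an admissible subgroup containing $H$ and $y$.

Let $x,x'\in X\setminus\Pi$, and consider the equation $gx=x'g'$ in the unknowns $g,g'$. Two solutions $(g,g')$ and $(g_1,g_1')$ satisfy $x^{-1}(g_1^{-1}g)x=g_1'^{-1}g'$. So, by (\ref{gap}), for sufficiently small $\varepsilon=\varepsilon(x,x')>0$ at most one solution has $\|g\|,\|g'\|\le\varepsilon$. Decrease $\varepsilon$ so that any such solution lies in $B\times B$, so that $\varepsilon<\|x\|/2$, and so that $\mu\varepsilon$ is rational. If this solution $(b,b')$ exists, call it the \emph{link} from $x$ to $x'$. Let $X^+$ be $X$ together with the elements $b$, $b'$, $bx$ for all links.

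Impose the following small system of conditions on unknowns $\varphi(x)$, $x\in X^+$.
\begin{itemize}
\item[(a)] $\varphi=f$ on $X^+\cap H$, and $\varphi(x)\varphi(x')=\varphi(xx')$ whenever $x,x',xx'\in X^+$.
\item[(b)] $\|\varphi(x)\|=\mu\|x\|$.
\item[(c)] For $x,x'\in X\setminus\Pi$: if $g\varphi(x)=\varphi(x')g'$ and $|g|,|g'|\le\mu\varepsilon(x,x')\ell$, then the link from $x$ to $x'$ exists and equals $(g,g')$.
\end{itemize}
Each instance of (c) is a single first-order formula.

\emph{A solution gives the extension.} Define $F=f$ on $\Pi$, and $F(bxb')=b\varphi(x)b'$ for $x\in X$ and $b,b'\in B$. By (a) the two definitions agree where both apply. Also by (a), every link satisfies $b\varphi(x)=\varphi(x')b'$, so $F$ is well defined. Up to elements of $B$, each reduced factorization of $z_s^{-1}z_t$ has the form $(z_s^{-1}z_r)(z_r^{-1}z_t)$. Thus $F$ respects inverses and reduced factorizations by (a), and multiplies norms by $\mu$ by (b).

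By (c), $F$ is injective on $\cX\setminus\Pi$. The link from $x$ to itself is $(1,1)$, so (c) also gives $\varphi(x)\notin\Pi$ for $x\in X\setminus\Pi$. Since $F(\Pi)=\Pi$, the map $F$ is injective on all of $\cX$. It is therefore a $\mu$-map. Lemma \ref{glue} extends it to a member of $\cF_\mu$. This agrees with $f$ on $\Pi\cup S$, hence on $H$.

\emph{Approximate solutions.} Take a finite subsystem and $\eta>0$. Let $X_0\subset X^+$ be a finite set containing all the elements involved, including $b$, $b'$, $bx$ for the relevant links. Apply Lemma \ref{approx} to $X_0$. By Lemma \ref{generic}, choose elements $w_e$ of norm $\mu r(e)$, for $e\in E$, whose segments overlap no translate of $H'o$. This is possible because $H'$ is admissible. Define
\[
\Phi:H*F(E)\to G,\qquad \Phi|_H=f,\qquad\Phi(e)=w_e.
\]
The image of a normal form traces a path made of segments in translates of $H'o$ and of translates of the $I_{w_e}$. Pieces of different kinds do not overlap. By Lemma \ref{generic}, two adjacent pieces of the second kind overlap only if the normal form contains $e^{\pm1}\cdot1\cdot e^{\mp1}$, which it does not. So the path is geodesic, $\|\Phi(u)\|=\mu r(u)$, and $\Phi$ is injective.

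Put $\varphi=\Phi\sigma$ on $X_0$. It satisfies (a), and it satisfies (b) in the form $\mu\|x\|\le\|\varphi(x)\|\le\mu(\|x\|+\eta)$. We show that it satisfies the chosen instances of (c) exactly.

Let $K$ be the image of $\Phi$, and let $\tau=\pi\Phi^{-1}:K\to G$. This homomorphism is identical on $B$, sends $\varphi(x)$ to $x$, and satisfies $\|\tau(g)\|\le\|g\|/\mu$. Let $Z$ be the union of the $K$-translates of $H'o$ and of the $I_{w_e}$. This is a subtree, each arc of which is covered by finitely many such translates. If $g\in G$ and $gZ$ overlaps $Z$, then $g\in K$. Indeed, for some $k,k'\in K$ the element $k'gk$ either moves an arc of $H'o$ into $H'o$, and so lies in $H'$, or makes two generic segments overlap, and so is trivial.

Now suppose that $g\varphi(x)=\varphi(x')g'$ with $\|g\|,\|g'\|\le\mu\varepsilon$. Since $\|\varphi(x)\|>2\mu\varepsilon$, the segment $gI_{\varphi(x)}$ overlaps $I_{\varphi(x')}$. Hence $g,g'\in K$. Applying $\tau$, we see that $(\tau(g),\tau(g'))$ is the link $(b,b')$ from $x$ to $x'$. By (a), the element $u=b^{-1}g$ satisfies $u\varphi(x)=\varphi(x)b'^{-1}g'$. So $u$ lies in $\ker\tau$ and moves both ends of $I_{\varphi(x)}$ by at most $\mu\varepsilon$. It remains to prove $u=1$.

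Suppose that $u$ is hyperbolic, with translation length $t$. Both ends of $I_{\varphi(x)}$ lie within $(\mu\varepsilon-t)/2$ of its axis, so $\|u^{-m}\varphi(x)\|\le\mu\varepsilon$ for some integer $m$. Applying $\tau$ gives $\|x\|\le\varepsilon$, a contradiction.

So $u$ is elliptic, and it fixes an arc of $I_{\varphi(x)}$. If this arc overlaps a translate of a generic segment, then $u=1$ by Lemma \ref{generic}. Otherwise $u$ fixes a point of $Ko$, so it is conjugate in $K$ into $B$. Then $\tau(u)=1$ again gives $u=1$.

This proves (c). By saturation the whole system has a solution.
\end{proof}

\begin{cor}\label{halve}
For every finite tuple $x$ in $G$ there is a tuple $x'$ with $\|x_i'\|=\|x_i\|/2$ that satisfies in $G$ the same group formulas with parameters from $B$.
\end{cor}

\begin{proof}
The set $\cF_{1/2}$ is non-empty by Lemma \ref{start}. By Proposition \ref{extend}, applied to its members and to their inverses in $\cF_2$, it is a back-and-forth system for the group $G$. Its members therefore preserve all group formulas. Take one whose domain contains $x$, and let $x'$ be the image of $x$.
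\end{proof}

\section{Decision algorithm}\label{sec:dec}

In this section we prove Theorems \ref{dec} and \ref{linear}.

\begin{prop}\label{witness}
Let $N$ be the group sort of a saturated model of $\cT$, let $\psi(p,x)$ be a group formula, and let $p$ be a tuple in $N$. If $\psi(p,x)$ has a solution in $N$, then it has one with $|x|\le C(|p|+1)$ for some $C\in\mathbb N$.
\end{prop}

\begin{proof}
We use induction on the number $n$ of quantifiers in $\psi$. For any number $\ell\ge1$ of the model, put
\[
G_\ell=\{g\in N:|g|\le C\ell\text{ for some }C\in\mathbb N\}.
\]
By the induction hypothesis, a formula with fewer than $n$ quantifiers and with parameters in $G_\ell$ has a solution in $G_\ell$ whenever it has one in $N$, truth being evaluated in $N$. The Tarski--Vaught argument then shows that $G_\ell$ and $N$ agree on all formulas with at most $n$ quantifiers and parameters in $G_\ell$. For $n=0$ this is automatic.

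By the least number principle, there is a solution $x$ of $\psi(p,x)$ with $\ell=|x|$ minimal. Suppose that $\ell>C(|p|+1)$ for all $C\in\mathbb N$. Then $\ell$ is infinite, and the previous two sections apply with $G=G_\ell$. The entries of $p$ lie in $B$, and $G\models\psi(p,x)$. Corollary \ref{halve} gives $x'$ with $G\models\psi(p,x')$ and $\|x'_i\|\le1/2$ for all $i$. Hence $N\models\psi(p,x')$ and $|x'|<\ell$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dec}]
In a saturated model of $\cT$, the elements of finite length are exactly those of $\Gamma$, by (T2). By Proposition \ref{witness} and the Tarski--Vaught test, $\Gamma$ is an elementary subgroup of $N$. Every model of $\cT$ has a saturated elementary extension. So every group sentence true in $\Gamma$ holds in all models of $\cT$, and by the completeness theorem it is provable from $\cT$.

Given a sentence, enumerate the consequences of $\cT$ until the sentence or its negation appears. The one that appears is true, because the axioms are.
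\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
For each $C$, the assertion of the theorem is a sentence $\beta_C$ of the two-sorted language, and $\beta_C$ implies $\beta_{C+1}$. If $\cT$ proved no $\beta_C$, compactness would give a saturated model with a tuple $p$ that violates them all. This contradicts Proposition \ref{witness}. So we find $C$ by enumerating the consequences of $\cT$.
\end{proof}

\section{Quantifier elimination algorithm}\label{sec:qe}

We now prove Theorem \ref{main}, allowing $\Gamma$ to be cyclic. Let $\phi(p)$ be a formula. Enumerate the boolean combinations $\theta(p)$ of $\forall\exists$-formulas. For each of them, use Theorem \ref{dec} to decide whether
\[
\Gamma\models\forall p\,\bigl(\phi(p)\leftrightarrow\theta(p)\bigr),
\]
and output the first $\theta$ for which this holds. Such a $\theta$ exists by the theorem of Sela \cite{Sela} stated at the beginning of the paper, or by the classical result if $\Gamma$ is cyclic. So the procedure stops, and Theorem \ref{main} follows. \qed

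\end{document}
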